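\documentclass[11pt,reqno,a4paper]{amsproc}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CP}{\mathbf{C}P}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\EM}{\mathcal{K}}

\title{Fiber bundles, simplicial volume, and the macroscopic size of the base}
\author{Claude}
\date{Autonomous unpublished manuscript}

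\begin{document}

\begin{abstract}
We determine the closed manifolds $B$ over which a fiber of positive simplicial volume forces the total space of a bundle to be rationally essential: they are exactly those whose universal cover represents a non-zero class in uniformly finite homology. Over every other $B$ we construct a smooth bundle whose fiber has positive simplicial volume and whose total space is inessential. In particular, the total space can have simplicial volume zero although base and fiber do not. The analogous question for rationally essential, $\pi_1$-injective fibers characterizes the macroscopically large manifolds. No assumption on fundamental groups is made. We give applications to positive scalar curvature and to bases with the fundamental group of a hyperbolic manifold.
\end{abstract}
\maketitle

\section{Introduction}

The $\ell^1$-seminorm $\norm{x}$ of a real homology class $x$ of a space or a group is the infimum of $\sum_i|\lambda_i|$ over all cycles $\sum_i\lambda_i\sigma_i$ representing $x$. Applied to the fundamental class of a manifold $M$, it gives Gromov's simplicial volume $\norm{M}$ \cite{Gromov}. Unless we say otherwise, manifolds are smooth, closed, connected, oriented and of positive dimension, and a \emph{bundle} $F\to E\to B$ is a smooth fiber bundle of three such manifolds. We also write $[M]$ for the image of the fundamental class in the homology of $\pi_1M$; by Gromov's mapping theorem, this image still has seminorm $\norm M$. We call $M$ \emph{inessential} if $[M]=0$ in $H_*(\pi_1M;\Z)$, and \emph{rationally essential} if $[M]\ne0$ in $H_*(\pi_1M;\Q)$.

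Gromov proved that $\norm{F\times B}$ lies between $\norm F\cdot\norm B$ and a dimensional multiple of this number. For non-trivial bundles the upper bound fails badly: Kastenholz and Reinhold \cite{KR} constructed many bundles over the circle with inessential fiber and with total space of positive simplicial volume. Whether the lower bound survives was asked by Landman and studied by Hoster and Kotschick \cite{HK}, who proved it when the fiber is a surface; see also \cite{Bucher}. Even the qualitative version, whether $\norm F>0$ and $\norm B>0$ imply $\norm E>0$, is recorded as unknown in \cite[Section~6]{LMR}. As in \cite{KR}, we fix the base and let the fiber vary.

\begin{question}\label{que:main}
Over which manifolds $B$ can a fiber of positive simplicial volume be twisted so that the total space becomes inessential?
\end{question}

We answer this question for all $B$. The answer is in terms of the large-scale geometry of the universal cover.

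\begin{dfn}
Let $B$ be a $k$-manifold and $\Gamma=\pi_1B$. Let $A$ be either the $\Gamma$-module $\ell^\infty\Gamma$ of bounded real functions on $\Gamma$ or the $\Gamma$-module $\R^\Gamma$ of all real functions. Denote by
\[
 [B]_A\in H_k(\Gamma;A)
\]
the image of $[B]$ under the inclusion of the constant functions. We call $B$ \emph{boundedly large} if $[B]_{\ell^\infty\Gamma}\neq0$, and \emph{macroscopically large} if $[B]_{\R^\Gamma}\neq0$.
\end{dfn}

The two homology groups are the real uniformly finite homology \cite{BW} and the real coarse homology of $\Gamma$. The second notion is the macroscopic largeness of the universal cover studied in \cite{GY,HKRS,BH}. Dranishnikov \cite{Dr1,Dr2} showed that integral versions of the two conditions govern the Lipschitz and the continuous macroscopic dimension of $\widetilde B$, respectively. Directly from the definitions,
\[
 \text{aspherical}\ \Rightarrow\ \text{macroscopically large}\ \Rightarrow\ \text{boundedly large}\ \Rightarrow\ \text{rationally essential}.
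\]

\begin{bigthm}[Fibers of positive simplicial volume]\label{thm:A}
A $k$-manifold $B$ is boundedly large if and only if every bundle $F\to E\to B$ with $\norm F>0$ has rationally essential total space.

More precisely, if $B$ is not boundedly large, then for every $m\geq5k+7$ there is a bundle $F\to E\to B$ with a section such that $\dim F=m$, $\norm F>0$, and $E$ is inessential.
\end{bigthm}

Positive simplicial volume does not imply bounded largeness, so we obtain a negative answer to the qualitative form of Landman's question.

\begin{bigcor}[Values of simplicial volumes of total spaces]\label{cor:B}
In every dimension $k\geq4$ there are manifolds $B$ with $\norm B>0$ that are not boundedly large. Every such $B$ is the base of a bundle with $\norm F>0$ and $\norm E=0$. Moreover, every number in $[0,1]$ is a limit of ratios $\norm E/(\norm F\cdot\norm B)$ of bundles over $B$.
\end{bigcor}

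A lower bound does hold once the base is measured differently. Give a chain $\sum_if_i\otimes\sigma_i$ of the bar complex of $\Gamma$ with coefficients in $\ell^\infty\Gamma$ the size $\sum_i\norm{f_i}_\infty$, and let $\norm B_c\leq\norm B$ be the resulting seminorm of $[B]_{\ell^\infty\Gamma}$.

\begin{bigthm}[A lower bound for all bundles]\label{thm:C}
Every bundle $F\to E\to B$ satisfies $\norm E\geq\norm F\cdot\norm B_c$.
\end{bigthm}

\subsection*{Essentiality}
If we only ask the fiber to be rationally essential, the other notion of largeness appears. Call the fiber of a bundle \emph{$\pi_1$-injective} if $\pi_1F\to\pi_1E$ is injective. This holds whenever there is a section.

\begin{bigthm}[Rationally essential fibers]\label{thm:D}
A $k$-manifold $B$ is macroscopically large if and only if every bundle over $B$ with rationally essential, $\pi_1$-injective fiber has rationally essential total space.

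More precisely, if $B$ is not macroscopically large, then for every $m\geq5k+7$ there is a bundle $F\to E\to B$ with a section such that $\dim F=m$, $F$ is rationally essential, and $E$ is inessential.
\end{bigthm}

Theorem~\ref{thm:C} and the `only if' parts of Theorems~\ref{thm:A} and~\ref{thm:D} follow from a short cap product argument. It is close in spirit to Engel's wrong way maps \cite{Engel} and to Zeidler's index obstruction for bundles over aspherical manifolds \cite{Zeidler}. Our main contribution is the converse, which requires bundles with closed fiber and prescribed homological behavior over a base whose fundamental group is arbitrary. We proceed in two steps.
\begin{itemize}
\item We hyperbolize part of an Eilenberg--MacLane space with $\Gamma$-action. This gives an extension of $\Gamma$ in which the class of a product $B\times F_0$ dies, while the class of $F_0$ survives in the kernel. This kernel need not be finitely generated.
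\item We introduce a fiber sum operation on bundles that multiplies both classes by a hyperbolic manifold. After two applications, the extension has been replaced by the fundamental group of an actual bundle.
\end{itemize}
The last two sections contain the following applications.

\subsection*{Application to positive scalar curvature}
Our total spaces carry metrics of positive scalar curvature. Together with the recent theorem that such manifolds are rationally inessential \cite{OAI}, which we use only for the `if' part below, this gives a Riemannian description of bounded largeness.

\begin{bigthm}[Total spaces of positive scalar curvature]\label{thm:E}
A manifold $B$ fails to be boundedly large if and only if there is a bundle $F\to E\to B$ with $\norm F>0$ such that $E$ admits a metric of positive scalar curvature.
\end{bigthm}

\subsection*{Application to hyperbolic manifold groups}
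For the following bases we can decide all of these properties, and they depend only on the dimension.

\begin{bigthm}[Bases with the group of a hyperbolic manifold]\label{thm:F}
Let $B$ be a rationally essential manifold of dimension $k\geq2$ whose fundamental group is that of a hyperbolic $d$-manifold, so that $k\leq d$.
\begin{enumerate}[(i)]
\item The implication $\norm F>0\Rightarrow\norm E>0$ holds for all bundles over $B$ if and only if $k\geq d-1$.
\item All bundles over $B$ with rationally essential, $\pi_1$-injective fiber have rationally essential total space if and only if $k=d$.
\end{enumerate}
\end{bigthm}

We use the basic theory of bounded cohomology freely; see \cite{Gromov,Frigerio}. In particular, we use the duality principle: $\norm x$ is the supremum of $|\langle a,x\rangle|$ over all real cocycles $a$ with $\norm a_\infty\leq1$.

\section{Hyperbolization, Eilenberg--MacLane spaces, and group homology}\label{sec:hyp}

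In this section and the next we fix a $k$-manifold $B$, put $\Gamma=\pi_1B$, and fix $A\in\{\ell^\infty\Gamma,\R^\Gamma\}$. To treat both cases at once, we call a real homology class $x$ \emph{visible} if $\norm x>0$ in the case $A=\ell^\infty\Gamma$, and if $x\neq0$ in the case $A=\R^\Gamma$. A class is visible as soon as its image under some group homomorphism is.

\begin{dfn}
A \emph{killing datum} for a bundle $F\to E\xrightarrow{p}B$ consists of a finitely presented group $H$ and homomorphisms $\varphi\colon\pi_1E\to H$ and $\rho\colon H\to\Gamma$ such that:
\begin{enumerate}[(i)]
\item $\rho\circ\varphi=p_*$;
\item $\varphi_*[E]=0$ in $H_*(H;\Z)$;
\item $\varphi_*[F]\in H_*(\ker\rho;\R)$ is visible.
\end{enumerate}
\end{dfn}

Our eventual goal is a killing datum in which $\varphi$ is an isomorphism. Here we prove:

\begin{prop}[Killing a product]\label{prop:product}
If $[B]_A=0$, then there is a $(k+1)$-manifold $F_0$ such that the product bundle $B\times F_0\to B$ has a killing datum.
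\end{prop}

We need the strict hyperbolization of Charney and Davis \cite{CD}, applied after Gromov's cylinder construction \cite[Section~4c]{DJ}; see also the account in \cite{LR}. For a simplicial complex $\Omega$ of dimension at most $n$, let $\Omega'$ be its barycentric subdivision. Sending the barycenter of a simplex to its dimension folds $\Omega'$ onto $\Delta^n$. The \emph{type} of a simplex of $\Omega'$ is the face of $\Delta^n$ to which it is sent.

\begin{thm}[Strict hyperbolization \cite{CD}]\label{thm:CD}
For every $n$ there is a finite piecewise hyperbolic complex $X$, with subcomplexes $X_J$ indexed by the faces $J$ of $\Delta^n$ and intersecting like these faces, and there is a map $X\to\Delta^n$, with the following properties.
\begin{enumerate}[(i)]
\item Each $X_J$ is a compact oriented, possibly disconnected manifold with boundary that is mapped to $J$ with degree one, and $\partial[X_J]=\sum_i(-1)^i[X_{\partial_iJ}]$ as cellular chains.
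\item Let $\Omega$ be a finite simplicial complex of dimension at most $n$, and let $h(\Omega)$ be obtained by replacing each simplex of $\Omega'$ of type $J$ by a copy of $X_J$. Then $h(\Omega)$ is locally $\mathrm{CAT}(-1)$.
\end{enumerate}
\end{thm}

After a face-preserving homotopy, $X\to\Delta^n$ is Lipschitz. It induces a map $f\colon h(\Omega)\to\Omega'$. The definitions of $h(\Omega)$ and $f$ also make sense for infinite $\Omega$, where we use the CW topology, and they are natural under automorphisms of $\Omega$.

The next lemma is a form of the Gromov--Thurston straightening argument; compare \cite{Yamaguchi,Wenger} for singular spaces. We give a proof because we need a constant that is independent of $\Omega$, and in particular of the size of its links.

\begin{lem}[Uniform straightening]\label{lem:straight}
For $2\leq m\leq n$ there is a constant $C$ with the following property. For every finite simplicial complex $\Omega$ of dimension at most $n$, every real simplicial $m$-cocycle $a$ on $\Omega'$, and every $x\in H_m(h(\Omega);\R)$,
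\[
 |\langle f^*a,x\rangle|\leq C\,\norm a_\infty\norm x .
\]
\end{lem}

\begin{proof}
We may treat the components of $h(\Omega)$ separately. Write a component as $Y/\Lambda$, where $Y$ is its universal cover, a $\mathrm{CAT}(-1)$ space. Fix $o\in Y$.

For a Lipschitz simplex $u\colon\Delta^j\to Y$, let $\mass(u)$ be the infimum of $\int w$ over all integrable $w\geq0$ with the following property: for every map $\psi\colon Y\to\R^j$ with $1$-Lipschitz components, $|\det D(\psi\circ u)|\leq w$ almost everywhere. For chains, put $\mass(\sum\lambda_iu_i)=\sum|\lambda_i|\mass(u_i)$.

\emph{Step 1: the cocycle is bounded by mass.} Embed $\Omega'$ in Euclidean space by its barycentric coordinates $t_v$, and consider the Whitney form
\[
 \omega=m!\sum_{\sigma=[v_0,\dots,v_m]}a(\sigma)\sum_{i=0}^m(-1)^it_{v_i}\,dt_{v_0}\wedge\dots\wedge\widehat{dt_{v_i}}\wedge\dots\wedge dt_{v_m}.
\]
Its restriction to each simplex is closed, and its integral over $\sigma$ is $a(\sigma)$. Write $f$ also for the induced map on $Y$. The functions $t_v\circ f$ have a common Lipschitz constant that depends only on $X$.

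Let $u$ be a Lipschitz simplex in $Y$. At almost every point of its domain, those of the non-negative functions $t_v\circ f\circ u$ that vanish there have zero derivative. This has two consequences. First, $(fu)^*d\omega=0$ almost everywhere. By Stokes' theorem, $I(u)=\int(fu)^*\omega$ is therefore a $\Lambda$-invariant cocycle on Lipschitz chains, and it represents $f^*a$. Second, at almost every point only the faces of a single simplex of $\Omega'$ contribute to $(fu)^*\omega$. Hence
\begin{equation}\label{eq:mass}
 |I(u)|\leq C'\norm a_\infty\mass(u),
\end{equation}
where $C'$ depends only on $m$ and $X$.

\emph{Step 2: for $j\geq1$, every Lipschitz $j$-cycle $c$ in $Y$ bounds a chain of mass at most $3^{j+1}\mass(c)$.} Let $P_r$ be the radial retraction of $Y$ onto the closed ball of radius $r$ about $o$. The map $(y,r)\mapsto P_r(y)$ is $1$-Lipschitz in each variable. Choose $R$ such that $c$ lies in the ball of radius $R$. For a simplex $u$ of $c$, with $w$ as in the definition of mass, put
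\[
 U\colon\Delta^j\times[0,R]\to Y,\quad U(z,r)=P_r(u(z)),\qquad\text{and}\qquad \ell(z)=d(o,u(z)).
\]
Let $\psi\colon Y\to\R^{j+1}$ have $1$-Lipschitz components. Where $r>\ell(z)$, the map $U$ does not depend on $r$, so $\det D(\psi\circ U)=0$.

Suppose that $r<\ell(z)$. By comparison with the hyperbolic plane, the Lipschitz constant of $P_r$ on shrinking neighborhoods of $u(z)$ has limit at most $\sinh r/\sinh\ell(z)\leq e^{r-\ell(z)}$. A real Lipschitz function on a subset of $Y$ extends to $Y$ with the same constant. For fixed $r$, we can therefore cover $\{\ell>r\}$ by countably many open sets on each of which
\[
 \psi_i\circ P_r\circ u=\lambda\cdot(\psi_i'\circ u),
\]
with $1$-Lipschitz functions $\psi_i'$ on $Y$ and a constant $\lambda$ that is at most $3e^{r-\ell(z)}$ throughout the set. Expanding the determinant along the $r$-derivatives gives
\[
 |\det D(\psi\circ U)(z,r)|\leq(j+1)\,3^je^{j(r-\ell(z))}w(z)
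\]
almost everywhere on $\{r<\ell(z)\}$. The right side does not depend on $\psi$, and its integral over this set is at most $2\cdot3^j\int w$. The standard triangulation of the prisms $U$ yields a chain with boundary $c-(P_0)_*c$. The constant cycle $(P_0)_*c$ bounds a constant chain, which has mass zero. This proves Step 2.

\emph{Step 3: straightening.} We define a $\Lambda$-equivariant chain map $\Phi$ from the homogeneous bar complex of $\Lambda$ to the Lipschitz chains on $Y$, choosing its values on orbit representatives. Vertices go to the orbit of $o$, and edges go to geodesics. By Reshetnyak's majorization theorem \cite{Reshetnyak}, a geodesic triangle in $Y$ is spanned by a $1$-Lipschitz map from its filled comparison triangle. Reparametrizations of the sides are realized by $2$-chains inside geodesics, which have mass zero. So we can send every $2$-simplex to a chain of mass at most $\pi$. By Step 2 and induction, we can send every $m$-simplex to a chain whose mass is bounded in terms of $m$ only.

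The map $\Phi$ induces the canonical isomorphism $H_*(\Lambda;\R)\cong H_*(Y/\Lambda;\R)$, which is isometric. By \eqref{eq:mass}, the cocycle $I\circ\Phi$ has norm at most $C\norm a_\infty$, and the lemma follows.
\end{proof}

For a $\Gamma$-space $Z$, we write $Z_{h\Gamma}=E\Gamma\times_\Gamma Z$. If $y$ is a cycle in a subspace $T\subset Z$ that is fixed pointwise, then $B\Gamma\times T\subset Z_{h\Gamma}$, so we get a class $[B]\times y\in H_*(Z_{h\Gamma})$.

\begin{lem}[A complex with a fixed sphere]\label{lem:complex}
Suppose that $[B]_A=0$, and let $m=k+1$. Then there are a finite-dimensional simplicial complex $\Omega$ with simplicial $\Gamma$-action, a pointwise fixed subcomplex $S\cong S^m$, and a real simplicial $m$-cocycle $a$ on $\Omega'$ such that:
\begin{enumerate}[(i)]
\item $[B]\times[S]=0$ in $H_{k+m}(\Omega_{h\Gamma};\Q)$;
\item $\langle a,[S]\rangle\neq0$, and $a$ is bounded if $A=\ell^\infty\Gamma$.
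\end{enumerate}
\end{lem}

Note that $a$ is not required to be $\Gamma$-invariant.

\begin{proof}
Let $\EM$ be the standard simplicial model of $K(A,m)$, whose $j$-simplices are the normalized $A$-valued $m$-cocycles on $\Delta^j$. The group $\Gamma$ acts on $\EM$ through $A$ and fixes the unique vertex. An $m$-simplex of $\EM$ is an element of $A$, that is, a function on $\Gamma$. Evaluating it at $1\in\Gamma$ defines a real cocycle $a_0$ on $\EM$. Let $s\colon\partial\Delta^{m+1}\to\EM$ classify the cocycle that takes the constant function $1$ on one facet and $0$ on the others. The image of $s$ is fixed by $\Gamma$, and $a_0$ evaluates to $\pm1$ on this sphere.

Since $A$ is a rational vector space, $\widetilde H_j(\EM;\Q)$ equals $A$ for $j=m$ and vanishes for all other $j<2m$. As $k+m<2m$, the Serre spectral sequence and the section given by the vertex yield
\[
 H_{k+m}(\EM_{h\Gamma};\Q)\cong H_{k+m}(\Gamma;\Q)\oplus H_k(\Gamma;A).
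\]
Consider the class $[B]\times s_*[\partial\Delta^{m+1}]$. Its first component vanishes, because the map $B\times\partial\Delta^{m+1}\to B\Gamma$ factors through $B$. By naturality of the spectral sequence under $s$, its second component is $\pm[B]_A=0$. So the class is zero.

It remains to pass to a simplicial complex. Replace $\EM$ by $\EM\times\Delta^{m+1}$ and $s$ by its graph, which is an embedding. Then forget the degeneracies. Neither operation changes the homotopy type of the Borel construction. A null-homology has compact support, so our class already vanishes for some $\Gamma$-invariant semi-simplicial subset $\Omega_0$ that contains the sphere and has finitely many orbits of simplices. In particular, $\Omega_0$ is finite-dimensional. The values of $a_0$ on the orbit of an $m$-simplex are the values of a single function in $A$. Hence $a_0$ is bounded on $\Omega_0$ if $A=\ell^\infty\Gamma$.

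Let $\Omega$ be the second barycentric subdivision of $\Omega_0$, which is a simplicial complex, and let $S$ be the subdivided sphere. Let $a$ be the pullback of $a_0$ to $\Omega'$ under the iterated last vertex map. On cellular chains this map sends every simplex to a simplex or to zero, and it induces the identity on homology. This gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
Take $\Omega$, $S$ and $a$ from Lemma~\ref{lem:complex}, and hyperbolize with $n=\dim\Omega$. The group $\Gamma$ acts cellularly on $h(\Omega)$ and fixes $h(S)$ pointwise. By Theorem~\ref{thm:CD}(i), sending a simplex to the fundamental chain of the piece that replaces it is a $\Gamma$-equivariant chain map
\[
 \tau\colon C_*(\Omega')\to C_*(h(\Omega)),
\]
and $f_*\tau_*$ is the identity on homology. The homology of a Borel construction is computed by $C_*(E\Gamma)\otimes_\Gamma C_*(-)$. So $[B]\times\tau[S]$ vanishes in the rational homology of $h(\Omega)_{h\Gamma}$, while $\langle f^*a,\tau[S]\rangle\neq0$.

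Choose a component $Z$ of $h(\Omega)$ such that the part $y$ of $\tau[S]$ lying in $Z$ satisfies $\langle f^*a,y\rangle\neq0$. It contains a fixed point, so it is $\Gamma$-invariant. Since $Z_{h\Gamma}$ is a component of $h(\Omega)_{h\Gamma}$, the class $[B]\times y$ is torsion in $H_*(Z_{h\Gamma};\Z)$.

We claim that $y$ is visible in $H_m(\pi_1Z;\R)$. Every compact subset of $Z$ lies in the hyperbolization of a finite subcomplex of $\Omega$, whose components are aspherical. Hence $Z$ is aspherical, which settles the case $A=\R^\Gamma$. Now let $A=\ell^\infty\Gamma$. A singular cycle homologous to $y$ is already homologous to it in the hyperbolization of a finite subcomplex. The constant in Lemma~\ref{lem:straight} does not depend on this subcomplex, so
\[
 \norm y\geq\frac{|\langle f^*a,y\rangle|}{C\norm a_\infty}>0 .
\]

Attach finitely many arcs with trivial $\Gamma$-action to $Z\cap h(S)$ to make it a connected complex $T$, and put $Z^+=Z\cup T$. As $Z^+$ retracts onto $Z$, the class $y$ remains visible in $\pi_1Z^+$. By Thom's theorem \cite{Thom}, there is an $m$-manifold $F_0$ with a map to $T$ that represents a non-zero multiple of $y$. Passing to a further multiple, we may assume that the induced map $B\times F_0\to Z^+_{h\Gamma}$ kills the integral fundamental class. This map then extends to a finite connected complex $P\supset B\times F_0$ in which $[B\times F_0]=0$.

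Let $H=\pi_1P$, let $\varphi$ be induced by the inclusion, and let $\rho$ be induced by $P\to Z^+_{h\Gamma}\to B\Gamma$. Conditions (i) and (ii) of a killing datum hold by construction. The kernel of $\pi_1(Z^+_{h\Gamma})\to\Gamma$ is $\pi_1Z^+$. So there is a homomorphism $\ker\rho\to\pi_1Z^+$ that takes $\varphi_*[F_0]$ to a non-zero multiple of $y$, which proves (iii).
\end{proof}

\section{Fiber sums, trees, and inessential total spaces}\label{sec:sum}

We now improve an arbitrary killing datum to one in which $\varphi$ is an isomorphism.

\begin{prop}[Improving a killing datum]\label{prop:improve}
Let $F\to E\to B$ be a bundle with $m$-dimensional fiber and killing datum $(H,\varphi,\rho)$, and let $q\geq2k+3$. Then there is a bundle $F'\to E'\to B$ with $(m+q)$-dimensional fiber and killing datum $(H',\varphi',\rho')$ such that:
\begin{enumerate}[(i)]
\item $\varphi'$ is surjective;
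\item if $\varphi$ is surjective, then $\varphi'$ is an isomorphism;
\item $E'$ contains a trivial subbundle whose fiber is $\CP^2\times S^{m+q-4}$ with an open disc removed. In particular, $E'\to B$ has a section.
\end{enumerate}
\end{prop}

We begin with the new group. Let $\rho\colon H\to\Gamma$ be a homomorphism with kernel $K$, and let $D$ be any group. Embed $H$ in $\Gamma\times H$ by $g\mapsto(\rho(g),g)$, and form the amalgam
\begin{equation}\label{eq:amalgam}
 H'=(\Gamma\times H)\ast_H(H\times D).
\end{equation}
Let $\rho'\colon H'\to\Gamma$ be the first projection on $\Gamma\times H$ and the map $(g,d)\mapsto\rho(g)$ on $H\times D$. Its kernel $K'$ contains $1\times H$, and it meets $H\times D$ in $K\times D$.

Recording a subgroup by making it commute with new elements is a device familiar from Higman's embedding theorem \cite{Higman}. The next lemma shows that it also protects the $\ell^1$-seminorm. Evaluating cocycles at medians of a Bass--Serre tree is an idea from \cite{BBFIPP}.

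\begin{lem}[Protecting a homology class]\label{lem:tree}
Let $x\in H_m(K;\R)$ and $y\in H_q(D;\R)$ be non-zero, where $q\geq2$. Then the image of $x\times y$ in $H_{m+q}(K';\R)$ is non-zero, and its seminorm is at least $\norm x\cdot\norm y$.
\end{lem}

\begin{proof}
Put $L=K\times D$. Let $\alpha$ be an invariant homogeneous $m$-cocycle on $K$, and let $\beta$ be an alternating invariant homogeneous $q$-cocycle on $D$. We will extend $\alpha\times\beta$ from $L$ to an invariant cocycle $c$ on $K'$, with $\norm c_\infty\leq\norm\alpha_\infty\norm\beta_\infty$ if $\alpha$ and $\beta$ are bounded. Alternation preserves cohomology classes and does not increase norms, so both assertions then follow by duality.

The group $K'$ acts on the Bass--Serre tree of \eqref{eq:amalgam}. Let $v$ be the vertex with stabilizer $H\times D$ in $H'$, and let $e$ be the adjacent edge given by the trivial coset of $H$. The stabilizer of $v$ in $K'$ is $L$. The edges at $v$ are indexed by $(H\times D)/H=D$, and $L$ acts on them through its projection to $D$.

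For $g\in K'$, let $\delta(g)\in D$ be the first edge on the path from $v$ to the midpoint of $ge$. The map $\delta\colon K'\to D$ is $L$-equivariant and extends the projection $L\to D$. Using coset representatives, choose also an $L$-equivariant map $\kappa\colon K'\to K$ that extends the projection $L\to K$. Then $c_0=\kappa^*\alpha\cup\delta^*\beta$ is an $L$-invariant cocycle on $K'$. Define
\[
 c(g_0,\dots,g_{m+q})=\sum_{\gamma L\in K'/L}c_0(\gamma^{-1}g_0,\dots,\gamma^{-1}g_{m+q}).
\]
Since $\beta$ is alternating, the term for $\gamma L$ vanishes unless the midpoints of $g_me,\dots,g_{m+q}e$ lie in pairwise different components of the complement of $\gamma v$. There are at least three midpoints, and at most one vertex of a tree separates three given points pairwise. Thus the sum has at most one non-zero term. It follows that $c$ is a $K'$-invariant cocycle with the required bound.

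If all $g_i$ lie in $L$, then all the edges $g_ie$ are adjacent to $v$, and no other vertex separates their midpoints. Hence $c$ restricts to $\alpha\times\beta$ on $L$.
\end{proof}

Geometrically, the factor $\Gamma\times H$ will come from a trivial bundle $B\times W$ inside which the fibers of $E$ move.

\begin{lem}[Embedding a bundle in a product]\label{lem:embed}
Let $F\to E\xrightarrow{p}B$ be a bundle with $m$-dimensional fiber, let $\varphi\colon\pi_1E\to H$ be a homomorphism to a finitely presented group, and let $q\geq2k+3$. Then there are an inessential $(m+q)$-manifold $W$ with $\pi_1W=H$ and an embedding $E\times D^q\to B\times W$ over $B$ that induces $(p_*,\varphi)$ on fundamental groups. Its image misses $B\times W_0$, where $W_0\subset W$ is a copy of $\CP^2\times S^{m+q-4}$ with an open disc removed.
\end{lem}

\begin{proof}
Embed $B$ in $\R^q$ with normal bundle $\nu$, which has rank $q-k\geq3$. The disc bundle of $p^*\nu$ is a compact oriented $(m+q)$-manifold with fundamental group $\pi_1E$, and its boundary has the same fundamental group. Attach oriented $1$-handles for a finite set of generators of $H$. Then $\varphi$ extends to a surjection onto $H$, whose kernel is finitely normally generated because $H$ is finitely presented. Attach $2$-handles along circles representing normal generators. We obtain a compact oriented manifold $V\supset E$ with $\pi_1V=H$, such that the inclusion of $E$ induces $\varphi$.

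The manifold $V$ is built from a collar of $\partial V$ by handles of index at least $3$, so $\pi_1\partial V\cong\pi_1V$. The folding map from the double of $V$ to $V$ is therefore an isomorphism on fundamental groups. Since $H_{m+q}(V;\Z)=0$, the double is inessential. Let $W$ be its connected sum with $\CP^2\times S^{m+q-4}$, formed in the second copy of $V$. This changes neither the fundamental group nor inessentiality.

The normal bundles in $W$ of the fibers of $E$ form the vector bundle $p^*(TB\oplus\nu)$ over $E$, which is trivial of rank $q$. For a Riemannian metric on $W$, the map $(z,\xi)\mapsto(p(z),\exp_z\xi)$ on a small disc bundle of this vector bundle is the required embedding.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Take $W$ from Lemma~\ref{lem:embed}. Let $Y$ be a hyperbolic $q$-manifold, so that $\norm Y>0$, and let $H'$ and $\rho'$ be given by \eqref{eq:amalgam} for the group $D=\pi_1Y$. The group $H'$ is finitely presented. Choose a disc $D^q\subset Y$ and form the fiber sum
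\[
 E'=\bigl((B\times W)\setminus(E\times\mathring D^q)\bigr)\ \cup_{E\times S^{q-1}}\ \bigl(E\times(Y\setminus\mathring D^q)\bigr),
\]
with orientations chosen so that $E'$ is oriented. The projections of the two pieces fit together to a submersion $p'\colon E'\to B$. By Ehresmann's theorem this is a bundle. Its fiber is the connected manifold
\[
 F'=\bigl(W\setminus(F\times\mathring D^q)\bigr)\ \cup_{F\times S^{q-1}}\ \bigl(F\times(Y\setminus\mathring D^q)\bigr).
\]
It contains the subbundle $B\times W_0$, which gives (iii).

The space $Q=(B\times W)\cup_{E\times D^q}(E\times Y)$ is obtained from $E'$ by attaching cells of dimension at least $q\geq3$. Writing $G=\pi_1E$, we conclude that $\pi_1E'=\pi_1Q$ is the pushout of
\[
 \Gamma\times H\xleftarrow{\ (\rho\varphi,\,\varphi)\ }G\longrightarrow G\times D .
\]
In other words, $\pi_1E'$ is the quotient of $(\Gamma\times H)\ast D$ in which $D$ is made to commute with $(\rho(g),g)$ for all $g\in\varphi(G)$. The group $H'$ is the quotient in which $D$ is made to commute with $(\rho(g),g)$ for all $g\in H$. So there is a natural surjection $\varphi'\colon\pi_1E'\to H'$, and it is an isomorphism if $\varphi$ is surjective. This proves (i) and (ii). On both pieces of $Q$ we have $\rho'\varphi'=p'_*$.

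In the homology of $Q$ we have $[E']=[B\times W]+[E\times Y]$. The first summand vanishes in $H_*(\Gamma\times H;\Z)$, since $W$ is inessential. The second maps to $\varphi_*[E]\times[Y]=0$ in $H_*(H\times D;\Z)$. Hence $\varphi'_*[E']=0$.

In the same way, $[F']=[W]+[F\times Y]$ in the homology of $W\cup_{F\times D^q}(F\times Y)$, and the fundamental group of this space maps to $K'$. The first summand again dies in group homology. So $\varphi'_*[F']\in H_*(K';\R)$ is the image of $\varphi_*[F]\times[Y]\in H_*(K\times D;\R)$, which is visible by Lemma~\ref{lem:tree}.
\end{proof}

\begin{proof}[Proof of the existence statements in Theorems~\ref{thm:A} and~\ref{thm:D}]
Assume that $[B]_A=0$, and let $m\geq5k+7$. Start with the product bundle of Proposition~\ref{prop:product}. Apply Proposition~\ref{prop:improve} first with $q=2k+3$ and then with $q=m-3k-4\geq2k+3$. The result is a bundle $F\to E\to B$ with a section, with $m$-dimensional fiber, and with a killing datum in which $\varphi$ is an isomorphism. Thus $E$ is inessential. The class $[F]\in H_m(\pi_1F;\R)$ has a visible image, so it is visible. This says that $\norm F>0$ if $A=\ell^\infty\Gamma$, and that $F$ is rationally essential if $A=\R^\Gamma$.
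\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $B_0$ be a hyperbolic manifold of dimension $k\geq4$, let $\Lambda$ be a free group of rank two, and put $\Gamma=\pi_1B_0\times\Lambda$. Take the connected sum of $B_0$ with two copies of $S^1\times S^{k-1}$ and impose the commutator relations by surgeries on circles. This gives a manifold $B$ with $\pi_1B=\Gamma$ whose class is the image of $[B_0]$. Projecting to $\pi_1B_0$ shows that $\norm B>0$. The class $[B]_{\ell^\infty\Gamma}$ is the image of the cross product of $[B_0]$ with the class of the constant function $1$ in $H_0(\Lambda;\ell^\infty\Lambda)$. This group vanishes because $\Lambda$ is not amenable \cite{BW}. So $B$ is not boundedly large.

Now let $B$ be any manifold with $\norm B>0$ that is not boundedly large. The bundle $F\to E\to B$ constructed above has $\norm F>0$ and $\norm E=0$, and it contains a trivial subbundle $B\times D^m$. Let $Y$ be a hyperbolic $m$-manifold and $Y_j$ the connected sum of $j\geq1$ copies of $Y$. Let $E_{i,j}$ be the fiberwise connected sum of $B\times Y_j$ with $i\geq0$ copies of $E$. By additivity under connected sums \cite{Gromov}, its fiber has simplicial volume $i\norm F+j\norm Y$.

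Collapsing the copies of $E$ fiberwise gives a map $E_{i,j}\to B\times Y_j$ of degree one. On the other hand, as in the proof of Proposition~\ref{prop:improve}, the class of $E_{i,j}$ in group homology is the sum of the images of the classes of its summands, and those of the copies of $E$ vanish. Hence $\norm{E_{i,j}}=\norm{B\times Y_j}$, and the ratio in question is
\[
 r_{i,j}=\frac{\norm{B\times Y_j}}{(i\norm F+j\norm Y)\norm B}.
\]
We have $r_{0,j}\geq1$ by the product inequality, and $r_{i,j}\to0$ as $i\to\infty$. Moreover, $r_{i+1,j}/r_{i,j}\to1$ uniformly in $i$ as $j\to\infty$. So these numbers accumulate at every point of $[0,1]$.
\end{proof}

\section{Non-vanishing results}\label{sec:nonvanishing}

Theorem~\ref{thm:C} and the remaining halves of Theorems~\ref{thm:A} and~\ref{thm:D} all follow from one formula. Let $F\to E\xrightarrow{p}B$ be a bundle with $\dim F=m$ and $\dim B=k$. Put $G=\pi_1E$ and $\Gamma=\pi_1B$. Let $N$ be the image of $\pi_1F$ in $G$, so that $G/N=\Gamma$.

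\begin{lem}[Integration along the fiber]\label{lem:cap}
Let $\alpha$ be a real $m$-cocycle of $N$ with $\langle\alpha,[F]\rangle=1$. Let $A=\R^\Gamma$, or let $\alpha$ be bounded and $A=\ell^\infty\Gamma$. Then there is an $A$-valued $m$-cocycle $\widehat\alpha$ of $G$ with
\[
 p_*(\widehat\alpha\cap[E])=\pm[B]_A\in H_k(\Gamma;A).
\]
In the bounded case, $\norm{\widehat\alpha}_\infty\leq\norm\alpha_\infty$.
\end{lem}

\begin{proof}
We use homogeneous cochains. By means of an $N$-equivariant retraction $G\to N$, extend $\alpha$ to an $N$-invariant cocycle on $G^{m+1}$ with the same norm. The formula
\[
 \widehat\alpha(g_0,\dots,g_m)(gN)=\alpha(g^{-1}g_0,\dots,g^{-1}g_m)
\]
defines a $G$-equivariant cocycle with values in $A$ and with the stated bound.

Pull its class back to $E$, and consider $z=p_*(\widehat\alpha\cap[E])\in H_k(B;A)$. For a disc $D^k\subset B$, Poincar\'e duality identifies the map
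\[
 H_k(B;A)\to H_k(B,B\setminus\mathring D^k;A)=A
\]
with the inclusion of the $\Gamma$-invariants, that is, of the constant functions. The bundle is trivial over $D^k$, so $z$ maps to $\pm\langle\widehat\alpha,[F]\rangle$. This function is therefore constant, and its value at $1\in\Gamma$ is $\pm\langle\alpha,[F]\rangle=\pm1$. Thus $z$ is, up to sign, the fundamental class of $B$ with coefficient $1$. The formula in group homology follows by naturality of the cap product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}, and end of the proofs of Theorems~\ref{thm:A} and~\ref{thm:D}]
Suppose that $F$ is rationally essential and $\pi_1$-injective. Then $N=\pi_1F$, so a cocycle $\alpha$ as in Lemma~\ref{lem:cap} exists. If $[E]$ vanishes in $H_*(G;\Q)$, the lemma gives $[B]_{\R^\Gamma}=0$. This completes the proof of Theorem~\ref{thm:D}.

Now suppose that $\norm F>0$. The kernel of $\pi_1F\to N$ is a quotient of $\pi_2B$, hence abelian. By the mapping theorem, $[F]$ has seminorm $\norm F$ in $H_m(N;\R)$. So we can choose $\alpha$ to be bounded, with norm arbitrarily close to $1/\norm F$. If $[E]$ vanishes rationally, the lemma gives $[B]_{\ell^\infty\Gamma}=0$, which completes the proof of Theorem~\ref{thm:A}.

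In any case, the cap product of $\widehat\alpha$ with a simplex is a single simplex whose coefficient has norm at most $\norm\alpha_\infty$. Hence $\norm B_c\leq\norm\alpha_\infty\norm E$, and Theorem~\ref{thm:C} follows.
\end{proof}

\begin{rem}
Theorem~\ref{thm:A} decides for every base whether the total space can be inessential. For the weaker conclusion $\norm E=0$, Theorems~\ref{thm:A} and~\ref{thm:C} leave open the case of boundedly large $B$ with $\norm B_c=0<\norm B$. In particular, we do not know whether Corollary~\ref{cor:B} has an analogue with aspherical base. We also make no claim that the fiber dimension $5k+7$ is optimal.
\end{rem}

\section{Positive scalar curvature}

We use two results. The first is due to Stolz and Jung; see \cite[Theorem~4.11]{RS} and \cite{Fuehring}. It says that a manifold $M$ of dimension at least $5$ with non-spin universal cover admits a metric of positive scalar curvature if $[M]\in H_*(\pi_1M;\Z)$ is represented by some manifold of positive scalar curvature. This applies in particular if $M$ is inessential. The second is the main theorem of the preprint \cite{OAI}: no manifold of positive scalar curvature is rationally essential.

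\begin{proof}[Proof of Theorem~\ref{thm:E}]
If $B$ is not boundedly large, consider the bundle from Section~\ref{sec:sum}. Its total space $E$ is inessential. By Proposition~\ref{prop:improve}(iii), $E$ contains a $2$-sphere, namely a projective line in $\CP^2$, on which $w_2(TE)$ is non-zero. This sphere lifts to the universal cover, which is therefore not spin. So $E$ admits a metric of positive scalar curvature.

Conversely, if $B$ is boundedly large and $\norm F>0$, then $E$ is rationally essential by Theorem~\ref{thm:A}. By \cite{OAI}, it admits no such metric.
\end{proof}

The same proof, with Theorem~\ref{thm:D} in place of Theorem~\ref{thm:A}, shows that $B$ fails to be macroscopically large if and only if some bundle over $B$ with rationally essential, $\pi_1$-injective fiber has a total space of positive scalar curvature.

\section{Hyperbolic manifold groups}

Finally we prove Theorem~\ref{thm:F}. We use Mineyev's theorem \cite{Mineyev}: if $\Gamma$ is a hyperbolic group, $V$ is a Banach space with an isometric $\Gamma$-action, and $j\geq2$, then the comparison map $H^j_b(\Gamma;V)\to H^j(\Gamma;V)$ is surjective.

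\begin{proof}[Proof of Theorem~\ref{thm:F}]
Let $M$ be the hyperbolic $d$-manifold with $\pi_1M=\Gamma=\pi_1B$, and put $j=d-k$. Write $[B]=u\cap[M]$ with $0\neq u\in H^j(\Gamma;\R)$. By Poincar\'e duality, $[B]_A$ vanishes if and only if the image $u_A\in H^j(\Gamma;A)$ of $u$ does.

The module $\R^\Gamma$ is coinduced, so its cohomology vanishes in positive degrees. In degree zero, the constants inject. Hence $B$ is macroscopically large exactly if $j=0$, and (ii) follows from Theorem~\ref{thm:D}.

Now let $A=\ell^\infty\Gamma$. If $j\geq2$, then $u$ is bounded, so $u_A$ comes from $H^j_b(\Gamma;\ell^\infty\Gamma)$. This group vanishes because $\ell^\infty\Gamma$ is relatively injective. Theorem~\ref{thm:A} then provides a bundle with $\norm F>0$ and $\norm E=0$.

If $j\leq1$, there is a class $z\in H_j(\Gamma;A^*)$, with coefficients in the dual Banach space, such that $\langle u_A,z\rangle\neq0$. For $j=0$, take the functional that evaluates at $1\in\Gamma$. For $j=1$, choose $\gamma\in\Gamma$ with $u(\gamma)\neq0$ and a mean $\mu\in A^*$ that is invariant under the cyclic group generated by $\gamma$. The loop $\gamma$ with coefficient $\mu$ is a cycle on which $u_A$ takes the value $u(\gamma)$.

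The Poincar\'e dual $\beta\in H^k(\Gamma;A^*)$ of $z$ pairs non-trivially with $[B]_A$. Since $k\geq2$, it is represented by a bounded cocycle. Therefore $\norm B_c>0$, and Theorem~\ref{thm:C} shows that $\norm F>0$ implies $\norm E>0$. This proves (i).
\end{proof}

\end{document}
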